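\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[a4paper,left=30mm,right=30mm,top=36mm,bottom=36mm]{geometry}
\usepackage{amssymb,amsmath}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}{Question}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fhi}{\varphi}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\Pp}{\mathcal{P}^{+}}
\newcommand{\Pm}{\mathcal{P}^{-}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1:}}

\begin{document}

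\title[Correctors in stationary ergodic media]{Existence of correctors in stochastic homogenization of elliptic equations in nondivergence-form}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the cell problem of a uniformly elliptic equation in nondivergence-form can be solved in every stationary ergodic medium. For each symmetric matrix there is a strictly subquadratic corrector with stationary second differences, and it is unique up to affine functions. The equation may be fully nonlinear and nonconvex, and no mixing is assumed. We deduce, again from ergodicity alone, that the two-scale expansion of the Hessian converges in measure, that linear equations satisfy a large-scale $C^{2,\alpha}$ estimate and a second-order Liouville theorem, and that smooth convex operators have $C^1$ effective operators. In dimensions $n\geq 3$, the Hessian of the corrector can fail to have a moment of any prescribed positive order.
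\end{abstract}

\maketitle

\section{Introduction}

We study the limit $\eps\searrow 0$ in the Dirichlet problem
\begin{align}\label{ueps}
\left\{\begin{aligned}-F\left(D^2u^{\eps},\frac{\cdot}{\eps},\omega\right) &= f& &\text{in }\Omega,\\
u^{\eps} &= g& &\text{on }\partial\Omega.\end{aligned}\right.
\end{align}
Here $\Omega\subset\R^n$, $n\geq 2$, is a bounded smooth domain, $f\in C(\bar\Omega)$, $g\in C(\partial\Omega)$, and $F$ is a random uniformly elliptic operator. The basic example is $F(M,y,\omega)=A(y,\omega):M$ for a random diffusion matrix $A$. All equations and differential inequalities are meant in the viscosity sense.

\smallskip

Our main result is that the cell problem associated with \eqref{ueps} has a solution as soon as the medium is stationary and ergodic (see Theorem \ref{Thm: Main}).

\smallskip

Let $\calS^n$ be the space of symmetric $n\times n$ matrices with the operator norm $|\cdot|$, and put $P_M(y):=\frac12My\cdot y$. We fix $0<\lambda\leq\Lambda$ and write
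\begin{align*}
\Pp(M):=\max_{\lambda I\leq B\leq\Lambda I}B:M,\qquad \Pm(M):=\min_{\lambda I\leq B\leq\Lambda I}B:M .
\end{align*}
Let $(\Sigma,\mathcal F,\PP)$ be a probability space with a measurable, measure-preserving and ergodic action $(\tau_z)_{z\in\R^n}$. A random continuous function $w$ on $\R^n$ is \emph{stationary} if, for every $z\in \R^n$, the difference $w(\cdot+z,\omega)-w(\cdot,\tau_z\omega)$ vanishes almost surely. It is \emph{stationary modulo affine functions} if this difference is almost surely affine, that is, if the second differences of $w$ are stationary. We usually omit $\omega$.

The map $F(M,y,\omega)$ is measurable in $\omega$ and continuous in $(M,y)\in\calS^n\times\R^n$. Throughout the paper we assume the following, with (F2) and (F3) holding almost surely.
\begin{itemize}
\item[(F1)] $F(M,\cdot)$ is stationary for every $M\in\calS^n$.
\item[(F2)] $\Pm(M-N)\leq F(M,y)-F(N,y)\leq\Pp(M-N)$ and $|F(0,y)|\leq K$ for all $M,N,y$, where $K$ is a constant.
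\item[(F3)] If $u_1,u_2,f_1,f_2$ are continuous in an open set, $F(D^2u_1,y)\geq f_1$ and $F(D^2u_2,y)\leq f_2$, then $\Pp(D^2(u_1-u_2))\geq f_1-f_2$.
\end{itemize}
Condition (F3) is a form of the comparison principle. It holds for linear operators with locally H\"older continuous coefficients and for Isaacs operators with Lipschitz coefficients; see Section \ref{Subsec: F3}.

\begin{definition}[corrector]\label{Def}
A corrector for $M\in\calS^n$ is a random continuous function $v$, stationary modulo affine functions, such that for some constant $\bar F(M)\in\R$, almost surely,
\begin{align}\label{cell}
F(M+D^2v,y)=\bar F(M)\quad\text{in }\R^n,\qquad \lim_{|y|\to\infty}\frac{v(y)}{|y|^2}=0 .
\end{align}
\end{definition}

For a linear operator and $M=\frac12(e_k\otimes e_l+e_l\otimes e_k)$, the equation reads $-A:D^2v^{kl}=a_{kl}-\bar a_{kl}$. In periodic media it has a periodic solution, and the fine theory of homogenization is built on this fact \cite{AL89,Eva92,KL16}. In particular, Guo, Sprekeler and Tran \cite{GST} sort periodic diffusion matrices into type-$\eps$ and type-$\eps^2$, according to their optimal rate of convergence, by means of a tensor formed from the $v^{kl}$. Their last question is what remains of their results in random media. There one meets a more basic difficulty, which is that the functions $v^{kl}$ have not been available in general.

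It is known that $u^\eps$ converges almost surely to the solution of an effective problem
\begin{align}\label{u}
\left\{\begin{aligned}-\bar F(D^2u) &= f& &\text{in }\Omega,\\
u &= g& &\text{on }\partial\Omega.\end{aligned}\right.
\end{align}
The proofs avoid \eqref{cell}. Papanicolaou and Varadhan \cite{PV82} and Yurinskii \cite{Yur82} treated linear equations through the invariant measure. Caffarelli, Souganidis and Wang \cite{CSW05} treated nonlinear equations through an obstacle problem. Rates under quantitative mixing assumptions were obtained in \cite{CS10,AS14}.

The closest earlier results on correctors concern linear equations in strongly decorrelated media. Under strong independence assumptions, Armstrong and Lin \cite{AL17} obtained optimal bounds for approximate correctors, a large-scale $C^{1,1}$ estimate, and stationary correctors in dimensions $n\geq5$. See also \cite{AFL22}, and \cite{GT25} for i.i.d.\ environments on the lattice. Recently, Huang and Ma \cite{HM26} constructed whole-space correctors and proved second-order excess decay for degenerate linear equations, as part of a quantitative theory with algebraic error bounds.

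For equations in divergence-form, ergodicity is enough \cite{Koz79,PV81}. The energy estimate bounds the gradients of approximate correctors in $L^2(\PP)$, a weak limit exists, and the ergodic theorem makes it sublinear. This argument has no counterpart here, because Hessians obey no $L^1$ bound when $n\geq3$. For Hamilton--Jacobi equations, correctors may really fail to exist \cite{LS03}; see \cite{CS17} for positive results in special directions. To our knowledge, the following question has been open even for linear equations in dimension three.

\begin{question}\label{Q}
Do correctors exist in every stationary ergodic medium?
\end{question}

\subsection{Main results}

We measure functions $w\in C(\R^n)$ by the seminorm
\begin{align*}
[w]:=\inf_{p\in\R^n}\ \sup_{y\neq0}\frac{|w(y)-w(0)-p\cdot y|}{|y|^2}\in[0,\infty],
\end{align*}
which controls $w$, modulo affine functions, at all scales at once. We write $\|X\|_n:=(\E|X|^n)^{1/n}$. Unless stated otherwise, the constants $C\geq 1$ and $\sigma\in(0,\frac12]$ depend only on $n,\lambda,\Lambda$. For $\delta>0$, the approximate corrector $v_{M,\delta}$ is the unique bounded solution of
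\begin{align}\label{approx}
\delta^2v_{M,\delta}=F(M+D^2v_{M,\delta},y)\quad\text{in }\R^n .
\end{align}

Our first theorem answers Question \ref{Q}.

\begin{theorem}[Existence and uniqueness of correctors]\label{Thm: Main}
For every $M\in\calS^n$ there is a corrector $v_M$. The constant $\bar F(M)$ is unique, and $v_M$ is almost surely unique up to an affine function. The operator $\bar F$ satisfies \emph{(F2)}. Moreover, the following hold for all $M,N\in\calS^n$ and $t,\delta>0$.
\begin{itemize}
\item[(i)] We have
\begin{align*}
\PP\big([v_M]>t\big)\leq C\Big(\frac{K+|M|}{t}\Big)^{\sigma},\qquad \PP\big([v_M-v_N]>t\big)\leq C\Big(\frac{|M-N|}{t}\Big)^{\sigma}.
\end{align*}
\item[(ii)] We have
\begin{align*}
\PP\big([v_M-v_{M,\delta}]>t\big)\leq C\,t^{-\sigma}\,\big\|\delta^2v_{M,\delta}(0)-\bar F(M)\big\|_n^{\sigma},
\end{align*}
and the right-hand side tends to zero as $\delta\searrow0$.
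\end{itemize}
\end{theorem}

From now on we normalize $v_M(0)=0$ and $Dv_M(0)=0$, which is possible by (i). The power tails in (i) cannot be upgraded to integrability.

\begin{remark}[Sharpness]\label{Rk: sharp}
Two features of Theorem \ref{Thm: Main} are unavoidable.
\begin{itemize}
\item[(i)] For every $n\geq3$ and $p>0$ there is a stationary ergodic, uniformly elliptic and uniformly Lipschitz $A$ with $\E|D^2v_M(0)|^p=\infty$ for some $M$; see Section \ref{Subsec: moments}. Thus correctors cannot be defined, as in divergence-form, by requiring that a stationary field have mean zero.
\item[(ii)] For nonconvex $F$, uniqueness fails if stationarity is dropped from Definition \ref{Def}; see Section \ref{Subsec: nonunique}.
\end{itemize}
\end{remark}

Our second theorem shows that the correctors describe the oscillations of $D^2u^\eps$. It is a nondivergence-form counterpart of the corrector theorem of Murat and Tartar \cite{MT97}, and it needs no regularity of $u$. The Hessians below are pointwise Hessians, which exist almost everywhere. We write $\calS^n_{\mathbb Q}$ for the set of symmetric matrices with rational entries, and $a\wedge b:=\min\{a,b\}$.

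\begin{theorem}[Two-scale expansion of the Hessian]\label{Thm: Hessian}
Almost surely, the following holds for all $\Omega,f,g$. The solutions $u^\eps$ of \eqref{ueps} converge uniformly to the solution $u$ of \eqref{u}, and for every measurable $N:\Omega\to\calS^n_{\mathbb Q}$,
\begin{align}\label{Hess}
\begin{split}
\limsup_{\eps\searrow0}\int_\Omega 1\wedge\Big|D^2u^\eps(x)-N(x)-(D^2v_{N(x)})\Big(\frac x\eps\Big)\Big|\,\mathrm dx\qquad&\\
\leq C\int_\Omega\big(1\wedge|D^2u-N|\big)^{\sigma}.&
\end{split}
\end{align}
If $F(M,y)=A(y):M$, then
\begin{align}\label{Hess lin}
D^2u^\eps-D^2u-\sum_{k,l=1}^n\partial^2_{kl}u\,(D^2v^{kl})\Big(\frac\cdot\eps\Big)\longrightarrow0\quad\text{in measure on }\Omega .
\end{align}
\end{theorem}

The right-hand side of \eqref{Hess} can be made as small as we please by choosing $N$ close to $D^2u$. The uniform convergence is the theorem of \cite{CSW05}. We do not use that theorem, so we obtain another proof of it along the way.

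Next let $F(M,y)=A(y):M$. By uniqueness, $\bar F(M)=\bar A:M$ for a matrix $\lambda I\leq\bar A\leq\Lambda I$, and we may take $v_M=\sum_{k,l}m_{kl}v^{kl}$ for all $M$ simultaneously. For $c\in\R$, the set
\begin{align*}
\calU_c:=\{\ell+P_M+v_M:\ \ell\text{ affine},\ \bar A:M=c\}
\end{align*}
consists of entire solutions of $A:D^2u=c$. Our third theorem extends the large-scale regularity theory of \cite{AL89,AL17} to all ergodic media. For equations in divergence-form, the analogous step was taken in \cite{GNO20}. We abbreviate $\|\cdot\|_{B}:=\|\cdot\|_{L^\infty(B)}$.

\begin{theorem}[Large-scale regularity and Liouville theorem]\label{Thm: Liouville}
Let $A$ be stationary and locally H\"older continuous with $\lambda I\leq A\leq\Lambda I$. Almost surely, the following hold for all $\alpha\in(0,1)$ and $c\in\R$.
\begin{itemize}
\item[(i)] There is $r_*=r_*(\omega,\alpha)<\infty$ such that, if $r_*\leq r\leq R$ and $A:D^2u=c$ in $B_R$, then, with $C=C(n,\lambda,\Lambda,\alpha)$,
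\begin{align}
\inf_{U\in\calU_c}\|u-U\|_{B_r}&\leq C\Big(\frac rR\Big)^{2+\alpha}\inf_{U\in\calU_c}\|u-U\|_{B_R},\label{C2a}\\
\inf_{\ell\text{ affine}}\|u-\ell\|_{B_r}&\leq Cr^2\big(R^{-2}\|u\|_{B_R}+|c|\big).\label{C11}
\end{align}
\item[(ii)] Every solution of $A:D^2u=c$ in $\R^n$ with $u(y)=\calO(|y|^{2+\alpha})$ at infinity belongs to $\calU_c$. For $c=0$, these solutions form a space of dimension $n(n+3)/2$, as for the Laplacian.
\end{itemize}
\end{theorem}

This identifies an obstruction to the rate $\calO(\eps^2)$ of \cite{GST} which is absent in periodic media.

\begin{corollary}[Rate $\calO(\eps^2)$ for quadratic data]\label{Cor}
Let $A$ be as in Theorem \ref{Thm: Liouville}, and let $\Omega=B_1$, $f=-\bar A:M$ and $g=P_M$, so that $u=P_M$. Almost surely, $\|u^\eps-u\|_{B_1}=\calO(\eps^2)$ if and only if $v_M-\ell$ is bounded on $\R^n$ for some affine $\ell$.
\end{corollary}

Our last theorem says that homogenization commutes with linearization. Results of this kind are known for periodic operators \cite{KL16}, and in divergence-form under a finite range of dependence \cite{AFK21}. We write $DF$ for the derivative in the matrix variable.

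\begin{theorem}[Differentiability of the effective operator]\label{Thm: C1}
Suppose that $F$ is differentiable in $M$, that it is convex or concave in $M$, and that for some $\gamma\in(0,1]$,
\begin{align}\label{F4}
|F(0,y)-F(0,z)|+|DF(M,y)-DF(N,z)|\leq K\big(|M-N|+|y-z|\big)^\gamma
\end{align}
for all $M,N,y,z$. Then $\bar F\in C^1(\calS^n)$, and $D\bar F(M)$ is the effective matrix of the stationary diffusion matrix $A_M(y):=DF(M+D^2v_M(y),y)$.
\end{theorem}

The main idea is to replace weak compactness by a Cauchy property. The difference of two approximate correctors is bounded, and it satisfies the extremal inequalities with a source that is small in $L^n(\PP)$. We apply Lin's $W^{2,\sigma}$ estimate \cite{Lin86}, in the form with globally touching paraboloids given in \cite{CC95}, on larger and larger balls. It shows that the difference is small in probability in the seminorm $[\,\cdot\,]$. The exponent $\sigma$ is too small for any averaging argument. This does no harm, because strict subquadraticity is preserved by limits in $[\,\cdot\,]$.

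\subsection{Structure of the paper}

Section \ref{Sec: proofs} contains the proofs of Theorems \ref{Thm: Main}--\ref{Thm: C1} and Corollary \ref{Cor}. In Section \ref{Sec: further} we verify (F3) for the standard classes of operators, and we carry two identities of \cite{GST} over to ergodic media. The examples announced in Remark \ref{Rk: sharp} are in Section \ref{Sec: counter}, and Section \ref{Sec: conc} lists some open questions.

\section{Proofs of the main results}\label{Sec: proofs}

\subsection{Tools}

For a ball $B$, put $\|h\|_{n,B}:=(|B|^{-1}\int_B|h|^n)^{1/n}$. For an open set $O$, a function $w\in C(O)$ and $x\in O$, let $\underline\Theta(w,O;x)$ be the least $t\in[0,\infty]$ such that, for some $p\in\R^n$,
\begin{align*}
w(y)\geq w(x)+p\cdot(y-x)-t|y-x|^2\qquad\forall y\in O .
\end{align*}
Set $\Theta(w,O;x):=\max\{\underline\Theta(w,O;x),\underline\Theta(-w,O;x)\}$. If this number is finite, then $w$ is differentiable at $x$ and
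\begin{align*}
\Theta(w,O;x)=\sup_{y\in O\setminus\{x\}}\frac{|w(y)-w(x)-Dw(x)\cdot(y-x)|}{|y-x|^2}.
\end{align*}
In particular, $\Theta(w,B_\rho;0)\nearrow[w]$ as $\rho\to\infty$. These quantities are lower semicontinuous under locally uniform convergence, hence measurable.

We use the following known facts. In (T1)--(T3), $w$ and $h$ are continuous on $\bar B_R$.
\begin{itemize}
\item[(T1)] \emph{ABP estimate} \cite[Theorem 3.6]{CC95}. If $\Pp(D^2w)\geq-h$ in $B_R$, then
\begin{align*}
\max_{\bar B_R}w\leq\max_{\partial B_R}w+CR^2\|h^+\|_{n,B_R}.
\end{align*}
\item[(T2)] \emph{$W^{2,\sigma}$ estimate} (\cite{Lin86}; \cite[Lemma 7.8]{CC95} after scaling and covering). If $\Pm(D^2w)\leq h$ in $B_R$, then for all $t>0$,
\begin{align*}
\frac{|\{x\in B_{R/2}:\underline\Theta(w,B_R;x)>t\}|}{|B_{R/2}|}\leq Ct^{-\sigma}\big(R^{-2}\|w\|_{B_R}+\|h^+\|_{n,B_R}\big)^\sigma .
\end{align*}
\item[(T3)] \emph{Regularity.} Suppose that $h\geq 0$ and
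\begin{align}\label{S}
\Pm(D^2w)\leq h,\qquad \Pp(D^2w)\geq-h .
\end{align}
Then $w$ satisfies the Krylov--Safonov H\"older estimate in the interior, and has a modulus of continuity up to the boundary that is controlled by that of its boundary values \cite[Section 4.3]{CC95}. Also, $w$ has a second-order Taylor expansion at almost every point \cite{Tru89,CCKS96}. At such a point, $|D^2w|\leq2\Theta$.
\item[(T4)] \emph{Solvability} \cite[Theorem 1.1]{CKLS99}. For a continuous uniformly elliptic operator, with or without a zeroth-order term as in \eqref{approx}, the Dirichlet problem in a smooth bounded domain with continuous data has a continuous solution.
\item[(T5)] \emph{Ergodic theorem.} If $X$ is a bounded random variable, then almost surely the average of $x\mapsto X(\tau_{Rx}\omega)$ over any ball tends to $\E X$ as $R\to\infty$.
\end{itemize}
Under \eqref{S}, (T2) applies to both $w$ and $-w$, so it holds with $\Theta$ in place of $\underline\Theta$. By (F3), if $F(D^2u_i,y)=f_i$ for $i=1,2$, then
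\begin{align}\label{diff}
\Pm(D^2(u_1-u_2))\leq f_1-f_2\leq\Pp(D^2(u_1-u_2)).
\end{align}

The next lemma is the basis of the paper.

\begin{lemma}[Stationary $W^{2,\sigma}$ estimate]\label{Lmm: stat}
Let $w$ be stationary modulo affine functions, let $h\geq0$ be bounded and stationary, and let $\kappa\geq0$. Suppose that, almost surely, \eqref{S} holds in $\R^n$ and $\limsup_{|y|\to\infty}|w(y)|/|y|^2\leq\kappa$. Then
\begin{align*}
\PP([w]>t)\leq Ct^{-\sigma}\big(\kappa+\|h(0)\|_n\big)^\sigma\qquad\forall t>0 .
\end{align*}
\end{lemma}

\begin{proof}
Fix $\rho>0$. Since $\Theta$ ignores affine functions, the law of $\Theta(w,B_\rho(x);x)$ does not depend on $x$. For $R>2\rho$ and $x\in B_{R/2}$ we have $\Theta(w,B_\rho(x);x)\leq\Theta(w,B_R;x)$. Averaging over $x\in B_{R/2}$ and using (T2), we get
\begin{align*}
\PP\big(\Theta(w,B_\rho;0)>t\big)\leq\E\Big[1\wedge Ct^{-\sigma}\big(R^{-2}\|w\|_{B_R}+\|h\|_{n,B_R}\big)^\sigma\Big].
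\end{align*}
Almost surely, $\limsup_{R\to\infty}R^{-2}\|w\|_{B_R}\leq\kappa$, and $\|h\|_{n,B_R}\to\|h(0)\|_n$ by (T5). We let $R\to\infty$, using Fatou's lemma for bounded variables, and then let $\rho\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm: Main}}

Fix $M$, and write
\begin{align*}
v_\delta:=v_{M,\delta},\qquad m_\delta:=\delta^2v_\delta,\qquad V_\delta(x):=m_\delta(x/\delta),\qquad K_M:=K+n\Lambda|M| .
\end{align*}
We first recall why \eqref{approx} is well posed. Solve the equation in $B_R$ with zero boundary values by (T4). The solution is bounded by $K_M/\delta^2$, so (T3) lets us send $R\to\infty$ along a subsequence. If $v$ and $v'$ are bounded solutions for the matrices $M$ and $N$, then $\Pp(M-N+D^2(v-v'))\geq\delta^2(v-v')$ by (F3). Testing at a maximum point of $v-v'-\eta|y|^2$ and letting $\eta\searrow0$ gives
\begin{align}\label{ell}
\delta^2(v-v')\leq\Pp(M-N).
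\end{align}
In particular $v_\delta$ is unique, and therefore stationary. By uniqueness and stability, it depends continuously on $F(\cdot,\cdot,\omega)$ for locally uniform convergence, so it is measurable.

We have $|V_\delta|\leq K_M$ and $F(M+D^2V_\delta,x/\delta)=V_\delta$. Hence $V_\delta$ satisfies \eqref{S} with $h=2K_M$, and by (T3),
\begin{align}\label{equi}
\text{the functions }V_\delta\text{ are uniformly bounded and equicontinuous on }\R^n .
\end{align}

The following lemma is essentially the homogenization theorem of \cite{CSW05}. We include a proof because we need it under (F1)--(F3) only. As in \cite{CSW05,CS10}, the point is that a source of one sign on a set of positive density is felt at large scales.

\begin{lemma}[The ergodic constant]\label{Lmm: const}
Let $\delta$ run through a sequence tending to zero. There is a constant $c\in\R$ such that $\|m_\delta(0)-c\|_n\to0$ along this sequence.
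\end{lemma}

\begin{proof}
\textbf{Step 0:} Put $c:=\limsup_{\delta}m_\delta(0)$. By \eqref{equi}, $m_\delta(z)-m_\delta(0)\to0$ for each $z$. Thus $c$ is invariant under the action, and it is almost surely constant by ergodicity. By dominated convergence,
\begin{align*}
\eta_\delta:=\|(m_\delta(0)-c)^+\|_n\longrightarrow0 .
\end{align*}
Fix $\omega$ such that the upper limit equals $c$, and such that (T5) holds for the countably many variables $((m_\delta(0)-c)^+)^n$ and $\mathbf 1_{\{m_\delta(0)<c-3n\Lambda t\}}$, $t\in\mathbb Q$. By \eqref{equi}, there is a subsequence $\delta_j\to0$ such that $V_{\delta_j}\to V$ locally uniformly and $V(0)=c$. For fixed $\delta$, consider
\begin{align*}
W_j(x):=V_{\delta_j}(x)-\delta_j^2\,v_\delta(x/\delta_j).
\end{align*}
Since $v_\delta$ is bounded, $W_j\to V$ locally uniformly. By \eqref{diff},
\begin{align}\label{Wj}
\Pp(D^2W_j)\geq V_{\delta_j}-m_\delta(\cdot/\delta_j).
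\end{align}

\step{1} We show that $V\equiv c$. We first claim that $\Pp(D^2V)\geq V-c$. Otherwise there are a ball $B$ and a smooth $\fhi$ with
\begin{align*}
\max_{\bar B}(V-\fhi)>\max_{\partial B}(V-\fhi),\qquad \Pp(D^2\fhi)<V-c\quad\text{on }\bar B .
\end{align*}
For large $j$, \eqref{Wj} and the subadditivity of $\Pp$ give $\Pp(D^2(W_j-\fhi))\geq c-m_\delta(\cdot/\delta_j)$ in $B$. We apply (T1) and let $j\to\infty$. By (T5),
\begin{align*}
\max_{\bar B}(V-\fhi)\leq\max_{\partial B}(V-\fhi)+C\,\mathrm{diam}(B)^2\,\eta_\delta .
\end{align*}
This is false for small $\delta$, which proves the claim. As $V$ is bounded, the argument used for \eqref{ell} gives $V\leq c$. Since $V(0)=c$, the strong maximum principle for $\Pp(D^2Z)-Z\geq0$, applied to $Z=V-c$, gives $V\equiv c$.

\step{2} We bound $m_\delta(0)$ from below. Fix $\delta$ and a rational $t>0$. By Step 1 and \eqref{Wj}, $c-W_j\to0$ uniformly on $B_1$ and
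\begin{align*}
\Pm(D^2(c-W_j))\leq h_j:=m_\delta(\cdot/\delta_j)-V_{\delta_j},\qquad \|h_j^+\|_{n,B_1}\longrightarrow\eta_\delta .
\end{align*}
If $\underline\Theta(c-W_j,B_1;x)\leq t$, then a paraboloid with Hessian $-2tI$ touches $c-W_j$ from below at $x$, and so $h_j(x)\geq-2n\Lambda t$. For large $j$, this forces $m_\delta(x/\delta_j)\geq c-3n\Lambda t$. Letting $j\to\infty$ in (T2) and using (T5), we obtain
\begin{align*}
\PP\big(m_\delta(0)<c-3n\Lambda t\big)\leq C(\eta_\delta/t)^\sigma .
\end{align*}
Together with $\eta_\delta\to0$, this shows that $m_\delta(0)\to c$ in probability. The variables are uniformly bounded, so they converge in $L^n(\PP)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: Main}]
\textbf{Step 1:} We construct a limit. By Lemma \ref{Lmm: const}, there are $c$ and $\delta_k\to0$ with $\|m_{\delta_k}(0)-c\|_n\leq4^{-k}$. The function $v_{\delta_k}-v_{\delta_{k+1}}$ is bounded and stationary. By \eqref{diff}, it satisfies \eqref{S} with $h=|m_{\delta_k}-m_{\delta_{k+1}}|$. Lemma \ref{Lmm: stat} with $\kappa=0$ gives
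\begin{align*}
\PP\big([v_{\delta_k}-v_{\delta_{k+1}}]>2^{-k}\big)\leq C2^{-k\sigma}.
\end{align*}
The same lemma with $h=2K_M$ shows that $[v_{\delta_k}]<\infty$ almost surely. So we may define
\begin{align*}
\hat v_k(y):=v_{\delta_k}(y)-v_{\delta_k}(0)-Dv_{\delta_k}(0)\cdot y .
\end{align*}
By the Borel--Cantelli lemma, $\sum_k[v_{\delta_k}-v_{\delta_{k+1}}]<\infty$ almost surely. Hence there is a random continuous function $v$ such that, almost surely,
\begin{align}\label{conv}
\sup_{y\neq0}\frac{|v(y)-\hat v_k(y)|}{|y|^2}\longrightarrow0 .
\end{align}

\step{2} We check that $v$ is a corrector. Almost surely $m_{\delta_k}(0)\to c$, and then $m_{\delta_k}\to c$ locally uniformly by \eqref{equi}. Since $F(M+D^2\hat v_k,y)=m_{\delta_k}$, stability of viscosity solutions gives $F(M+D^2v,y)=c$. Each $\hat v_k$ grows at most linearly, so \eqref{conv} implies $v(y)=o(|y|^2)$. Finally, fix $z$. Almost surely, \eqref{conv} holds for both $\omega$ and $\tau_z\omega$. Then $v(\cdot+z,\omega)-v(\cdot,\tau_z\omega)$ is a locally uniform limit of affine functions, and hence affine.

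\step{3} We prove uniqueness. Let $v,v'$ be correctors for $M$ with constants $c\geq c'$. Then $\Pp(D^2(v-v'))\geq c-c'$. For each $\eta>0$, the function $v-v'-\eta|y|^2$ attains its maximum, so $c-c'\leq2n\Lambda\eta$. Thus $c=c'$. Lemma \ref{Lmm: stat} with $h=0$ and $\kappa=0$ now gives $[v-v']=0$ almost surely, which means that $v-v'$ is affine.

\step{4} We prove the remaining assertions. Steps 1 and 2 can be started from any sequence of parameters tending to zero. By Step 3, the constant of Lemma \ref{Lmm: const} is always $\bar F(M)$. Therefore $\|m_\delta(0)-\bar F(M)\|_n\to0$ as $\delta\searrow0$. By \eqref{ell} and $|m_\delta|\leq K_M$, the operator $\bar F$ satisfies (F2). The functions
\begin{align*}
v_M,\qquad v_M-v_N,\qquad v_M-v_{M,\delta}
\end{align*}
satisfy \eqref{S} with $h=2K_M$, $h=2n\Lambda|M-N|$ and $h=|m_\delta-\bar F(M)|$, respectively. Lemma \ref{Lmm: stat} with $\kappa=0$ gives (i) and (ii).
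\end{proof}

\subsection{Proof of Theorem \ref{Thm: Hessian}}

In this subsection and the next, we fix $\omega$ such that (F2) and (F3) hold and $v_M$ satisfies \eqref{cell} for all $M\in\calS^n_{\mathbb Q}$. We begin with a version of the perturbed test function argument of Evans \cite{Eva92}.

\begin{lemma}\label{Lmm: limit}
Let $R_j\to\infty$, and let $F(D^2u_j,R_jx)=f_j$ in an open set, with $u_j,f_j$ continuous. If $u_j\to u_\infty$ and $f_j\to f_\infty$ locally uniformly, then $\bar F(D^2u_\infty)=f_\infty$.
\end{lemma}

\begin{proof}
Let $M\in\calS^n_{\mathbb Q}$. We apply \eqref{diff} to $u_j$ and $P_M+R_j^{-2}v_M(R_j\cdot)$. The second function tends to $P_M$ locally uniformly, so
\begin{align*}
\Pm(D^2u_\infty-M)\leq f_\infty-\bar F(M)\leq\Pp(D^2u_\infty-M).
\end{align*}
If a test function $\fhi$ touches $u_\infty$ at $x_0$, we let $M\to D^2\fhi(x_0)$ and obtain the required inequality.
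\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: Hessian}]
By (T1) and (T3), the functions $u^\eps$ are bounded and equicontinuous on $\bar\Omega$. By Lemma \ref{Lmm: limit}, each of their limits solves \eqref{u}, and this problem has only one solution. So $u^\eps\to u$ uniformly. Let $e_\eps$ and $b$ denote the integrands on the left and on the right of \eqref{Hess}.

\step{1} We prove a local estimate. For almost every $x_0\in\Omega$, the function $u$ has a second-order expansion at $x_0$, and $x_0$ is both a Lebesgue point of $b$ and a density point of $\{N=N(x_0)\}$. Fix such a point, and put $M:=N(x_0)$ and $a:=|D^2u(x_0)-M|$. Let $\ell$ be the affine function for which $u-P_M-\ell$ vanishes to first order at $x_0$, and set
\begin{align*}
w^\eps:=u^\eps-P_M-\eps^2v_M(\cdot/\eps)-\ell .
\end{align*}
By \eqref{diff}, $w^\eps$ satisfies \eqref{S} with $h=|f+\bar F(M)|$. Also $f(x_0)=-\bar F(D^2u(x_0))$. With $o(1)$ referring to the limit $\rho\searrow0$, we therefore have
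\begin{align*}
\lim_{\eps\searrow0}\rho^{-2}\|w^\eps\|_{B_\rho(x_0)}+\|h\|_{n,B_\rho(x_0)}\leq Ca+o(1).
\end{align*}
We apply (T2) in $B_\rho(x_0)$, use $|D^2w^\eps|\leq2\Theta$, and integrate over $t\in(0,1)$. Since $e_\eps=1\wedge|D^2w^\eps|$ almost everywhere on $\{N=M\}$, and $e_\eps\leq1$, we find for $B:=B_{\rho/2}(x_0)$ that
\begin{align*}
\limsup_{\eps\searrow0}\frac1{|B|}\int_Be_\eps\leq C(1\wedge a)^\sigma+o(1)\leq\frac C{|B|}\int_Bb+o(1).
\end{align*}

\step{2} Let $\eta>0$. By Step 1, almost every point of $\Omega$ is the center of arbitrarily small balls $B$ with $\limsup_\eps\int_Be_\eps\leq\int_B(Cb+\eta)$. By Vitali's theorem, finitely many disjoint such balls cover $\Omega$ up to a set of measure $\eta$. Summing over them and letting $\eta\searrow0$ proves \eqref{Hess}.

\step{3} In the linear case $v_{N}=\sum_{k,l} n_{kl}v^{kl}$. By (T2), applied on a large ball to $\eps^2v^{kl}(\cdot/\eps)$, the set $\{x\in\Omega:|D^2v^{kl}(x/\eps)|>t\}$ has measure tending to zero as $t\to\infty$, uniformly in $\eps\in(0,1]$. So \eqref{Hess lin} follows from \eqref{Hess} by choosing $N$ uniformly close to $D^2u$.
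\end{proof}

\subsection{Proof of Theorem \ref{Thm: Liouville} and its corollary}

With the correctors in hand, we can use the compactness method of Avellaneda and Lin \cite{AL89}.

\begin{proof}[Proof of Theorem \ref{Thm: Liouville}]
\textbf{Step 0:} Since $M\mapsto v_M$ is linear, there is $r_*$ such that
\begin{align}\label{small}
\|v_M\|_{B_r}\leq\tfrac18|M|r^2\qquad\forall M\in\calS^n,\ r\geq r_* .
\end{align}
There is also $C_0=C_0(n,\lambda,\Lambda)$ with the following property. If $\bar A:D^2z=0$ and $|z|\leq1$ in $B_1$, then the second-order Taylor polynomial $Q$ of $z$ at $0$ satisfies $|D^2Q|\leq C_0$ and $|z-Q|\leq C_0|x|^3$ in $B_{1/2}$. Choose $\theta\in(0,\frac12)$ with $C_0\theta^3\leq\frac12\theta^{2+\alpha}$.

\step{1} We cla im that, after enlarging $r_*$, the following holds for all $R\geq r_*$. If $A:D^2w=0$ and $|w|\leq R^2$ in $B_R$, then there is $U=\ell+P_M+v_M\in\calU_0$ with
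\begin{align*}
|M|\leq C_0,\qquad\|w-U\|_{B_{\theta R}}\leq\theta^{2+\alpha}R^2 .
\end{align*}
Suppose that this fails for functions $w_j$ and radii $R_j\to\infty$. By (T3) and Lemma \ref{Lmm: limit}, a subsequence of $R_j^{-2}w_j(R_j\cdot)$ converges locally uniformly in $B_1$ to a function $z$ as in Step 0. With $M:=D^2Q$, the function $R_j^2Q(\cdot/R_j)+v_M$ belongs to $\calU_0$ and satisfies the required bounds for large $j$. This is a contradiction.

\step{2} We iterate. Let $U^0\in\calU_c$, $E:=R^{-2}\|u-U^0\|_{B_R}$ and $R_k:=\theta^kR$. As long as $R_k\geq r_*$, Step 1 provides $U^k=\ell^k+P_{M^k}+v_{M^k}\in\calU_c$ with
\begin{align*}
\|u-U^k\|_{B_{R_k}}\leq E\theta^{k\alpha}R_k^2,\qquad|M^k-M^0|\leq C_0E\sum_{i<k}\theta^{i\alpha}.
\end{align*}
Choosing $k$ with $R_{k+1}<r\leq R_k$ gives \eqref{C2a}. For \eqref{C11}, start from $\ell^0=0$ and $M^0=cI/\tr\bar A$. By \eqref{small}, both $E$ and $|M^k|$ are at most $C(R^{-2}\|u\|_{B_R}+|c|)$. Then \eqref{C11} holds with $\ell=\ell^k$, again by \eqref{small}.

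\step{3} We prove (ii). Apply \eqref{C2a} with an exponent in $(\alpha,1)$, and let $R\to\infty$. As $\calU_c$ is a finite-dimensional affine space, $u$ agrees on each ball $B_r$ with an element of $\calU_c$. Taking a second difference along an eigenvector of $M$ and using \eqref{small}, we see that
\begin{align*}
\|\ell+P_M+v_M\|_{B_r}\geq\tfrac18|M|r^2\qquad\forall r\geq r_* .
\end{align*}
So this element does not depend on $r\geq r_*$, and $u\in\calU_c$. The same inequality shows that $(\ell,M)\mapsto\ell+P_M+v_M$ is injective, which gives the dimension of $\calU_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
If $v_M-\ell$ is bounded, then $u^\eps-P_M-\eps^2(v_M-\ell)(\cdot/\eps)$ solves the homogeneous equation and is $\calO(\eps^2)$ on $\partial B_1$. The maximum principle gives the rate.

Conversely, suppose that the rate holds. The functions $\eps^{-2}(u^\eps-P_M)(\eps\,\cdot)$ are then uniformly bounded solutions of the equation in \eqref{cell} on $B_{1/\eps}$. By (T3), a subsequence converges to a bounded entire solution $\phi$. By Theorem \ref{Thm: Liouville}(ii), $v_M-\phi\in\calU_0$. Being strictly subquadratic, this function is affine.
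\end{proof}

\subsection{Proof of Theorem \ref{Thm: C1}}

The coefficient $A_M$ is locally H\"older continuous, but we have no uniform bound on its H\"older norm. We therefore need a stability result that does not require one.

\begin{lemma}[Continuity of the effective matrix]\label{Lmm: cont}
Let $A_j$ and $A$ be stationary and locally H\"older continuous, with values between $\lambda I$ and $\Lambda I$. If $A_j(0)\to A(0)$ in probability, then $\bar A_j\to\bar A$.
\end{lemma}

\begin{proof}
\textbf{Step 1:} For every operator satisfying (F1)--(F3), and all $c\in\R$ and $\delta>0$, we claim that
\begin{align}\label{cert}
|\bar F(M)-c|\leq C\|\delta^2v_{M,\delta}(0)-c\|_n .
\end{align}
Suppose that $a:=\bar F(M)-c>0$; the other case is symmetric. By \eqref{diff}, the function $w:=v_M-v_{M,\delta}-\frac a{2n\Lambda}|y|^2$ satisfies $\Pp(D^2w)\geq c-\delta^2v_{M,\delta}$. We bound $w(0)$ by (T1) in $B_R$, divide by $R^2$ and let $R\to\infty$. By (T5), this gives \eqref{cert}.

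\step{2} Fix $M$ and $\delta$, and let $v^j$ and $v$ solve \eqref{approx} for $A_j$ and $A$. They are $C^2$ by the Schauder estimates. We show that $v^j(0)\to v(0)$ in $L^n(\PP)$. By stationarity, every subsequence has a further subsequence along which $A_j\to A$ in $L^n_{\mathrm{loc}}(\R^n)$ almost surely. Along it, the difference $z_j:=v^j-v$ is bounded by $L:=2n\Lambda|M|\delta^{-2}$, and
\begin{align*}
A_j:D^2z_j-\delta^2z_j=(A-A_j):(M+D^2v)\longrightarrow0\quad\text{in }L^n_{\mathrm{loc}}(\R^n).
\end{align*}
The function $\beta(y):=LR^{-2}(|y|^2+2n\Lambda\delta^{-2})$ satisfies $A_j:D^2\beta\leq\delta^2\beta$, and $\beta\geq L$ on $\partial B_R$. The Aleksandrov maximum principle \cite[Theorem 9.1]{GT01}, applied to $\pm z_j-\beta$ in $B_R$, gives $\limsup_j|z_j(0)|\leq\beta(0)$. We let $R\to\infty$ and use bounded convergence.

\step{3} Apply \eqref{cert} to $A_j$ with $c=\bar A:M$. By Step 2,
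\begin{align*}
\limsup_{j\to\infty}|(\bar A_j-\bar A):M|\leq C\|\delta^2v(0)-\bar A:M\|_n .
\end{align*}
The right-hand side tends to zero with $\delta$, by Theorem \ref{Thm: Main}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: C1}]
By \eqref{F4} and the interior estimate for convex or concave equations \cite[Theorem 8.1]{CC95}, the Hessian $H_M:=M+D^2v_M$ is locally H\"older continuous. It is also stationary. For $M,N\in\calS^n$, define
\begin{align*}
A_{M,N}(y):=\int_0^1DF\big((1-s)H_M(y)+sH_N(y),y\big)\,\mathrm ds .
\end{align*}
This field is stationary and locally H\"older continuous, it lies between $\lambda I$ and $\Lambda I$, and $A_{M,M}=A_M$. Subtracting the two cell problems gives
\begin{align*}
A_{M,N}:\big(N-M+D^2(v_N-v_M)\big)=\bar F(N)-\bar F(M).
\end{align*}
Thus $v_N-v_M$ is a corrector of $A_{M,N}$ for the matrix $N-M$. By uniqueness of the constant,
\begin{align}\label{secant}
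\bar F(N)-\bar F(M)=\bar A_{M,N}:(N-M).
\end{align}
As $N\to M$, Theorem \ref{Thm: Main}(i) shows that $H_N(0)\to H_M(0)$ in probability. By \eqref{F4}, both $A_{M,N}(0)$ and $A_N(0)$ tend to $A_M(0)$ in probability. Lemma \ref{Lmm: cont} gives $\bar A_{M,N}\to\bar A_M$ and $\bar A_N\to\bar A_M$. By \eqref{secant}, the first limit says that $D\bar F(M)=\bar A_M$. The second says that $D\bar F$ is continuous.
\end{proof}

\section{Further analysis on the hypotheses and the correctors}\label{Sec: further}

\subsection{Operators satisfying (F3)}\label{Subsec: F3}

Suppose that (F3) fails. Then there are a small ball $B$, a smooth $\fhi$ and a constant $b$ such that
\begin{align*}
\max_{\bar B}(u_1-u_2-\fhi)>\max_{\partial B}(u_1-u_2-\fhi),\qquad f_2<b<f_1-\Pp(D^2\fhi)\quad\text{on }\bar B .
\end{align*}
In particular $u_2+\fhi$ is a strict supersolution of $F=f_1$ in $B$, and the comparison principle is violated. So (F3) holds whenever the comparison principle does. By \cite[Section III]{IL90}, this is the case under (F2) if
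\begin{align*}
|F(M,y)-F(M,z)|\leq K(1+|M|)|y-z| .
\end{align*}

Condition (F3) also holds if $F(D^2z,y)=b$ has a solution $z\in C^2(B)\cap C(\bar B)$ with $z=u_2$ on $\partial B$. Indeed, $z\leq u_2$ because $f_2<b$. Hence $u_1-z-\fhi$ has an interior maximum, and there $f_1\leq b+\Pp(D^2\fhi)$, a contradiction. Such a $z$ exists for linear operators with locally H\"older continuous coefficients. By (T4) and \cite[Theorem 8.1]{CC95}, it also exists for the operators of Theorem \ref{Thm: C1}.

\subsection{Structural identities}

Uniqueness allows us to transfer the formulas for periodic correctors in \cite{GST} to ergodic media. Let $A$ be as in Theorem \ref{Thm: Liouville}, and let $a$ be a bounded, stationary and locally H\"older continuous scalar function. Theorem \ref{Thm: Main}, applied to the operator $N\mapsto A:N+a$ at $N=0$, gives a constant $\bar a$ and a normalized corrector $w$ with $-A:D^2w=a-\bar a$.

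\begin{remark}[Two identities]
The following hold almost surely.
\begin{itemize}
\item[(i)] If $A=A_0+aM$ with constant $A_0,M\in\calS^n$, then $\bar A=A_0+\bar aM$ and $v^{kl}=m_{kl}w$.
\item[(ii)] If $A=aB$, where $B$ is stationary, uniformly elliptic and locally H\"older continuous with correctors $v_B^{kl}$, then $\bar A=\bar a\bar B$ and $v^{kl}=v_B^{kl}+\bar b_{kl}w$.
\end{itemize}
In each case the proposed function solves the cell equation, by direct substitution, and has the other properties required in Definition \ref{Def}.
\end{remark}

\section{Counterexamples}\label{Sec: counter}

\subsection{A corrector whose Hessian has no $p$-th moment}\label{Subsec: moments}

\begin{theorem}\label{Thm: moments}
Let $n\geq3$, $p>0$ and $M:=\mathrm{diag}(1,-1,0,\dots,0)$. There are $\Lambda=\Lambda(n,p)$ and a stationary ergodic field $A$, with $I\leq A\leq\Lambda I$ and Lipschitz constant at most one, such that $\E|D^2v_M(0)|^p=\infty$.
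\end{theorem}

\begin{proof}
The building blocks are staircase laminates, in the manner of \cite{CFM05}.

\step{0} Fix $T\geq4$ with $T^p\geq8$. Let $\mathcal C\subset\calS^n$ be the open cone of matrices with $\lambda_{\max}>0>\lambda_{\min}$ and $\frac1{2T}<\lambda_{\max}/|\lambda_{\min}|<2T$. For $X\in\mathcal C$, write $X=X_+-X_-$ for its decomposition into positive and negative parts, and put
\begin{align*}
G(X):=I+(\tr X)^-\frac{X_+}{X_+:X_+}+(\tr X)^+\frac{X_-}{X_-:X_-}.
\end{align*}
Then $G$ is locally Lipschitz on $\mathcal C$, and $G(X):X=0$, $I\leq G\leq(1+2nT)I$ and $G(M)=I$.

\step{1} For each $k\geq1$, we construct $\fhi_k\in C_c^\infty(B_1)$ with
\begin{align}\label{lam}
|\fhi_k|\leq1,\qquad M+D^2\fhi_k\in\mathcal C,\qquad\int_{B_1}|M+D^2\fhi_k|^p\geq2^k|B_1| .
\end{align}
We use the standard splitting operation. Suppose that a smooth function has constant Hessian $X$ on a bounded open set $O$, where $X=\theta X_1+(1-\theta)X_2$, the difference $X_1-X_2$ is a multiple of $e_i\otimes e_i$, and the segment $[X_1,X_2]$ lies in $\mathcal C$. Add the function $\chi(x)m^{-2}\zeta(mx_i)$. Here $\chi\in C_c^\infty(O;[0,1])$ equals one on most of $O$, and $\zeta$ is smooth and periodic, with $X+\zeta''e_i\otimes e_i$ lying in the segment and equal to one of its endpoints on most of a period. For large $m$ the added function is uniformly small, and the new Hessian stays in $\mathcal C$. It equals $X_1$ and $X_2$ on open sets whose measures are as close as we like to $\theta|O|$ and $(1-\theta)|O|$.

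We only change the first three diagonal entries. Call a matrix \emph{good of size $s$} if these entries are a permutation of $(s,-s,x)$ with $|x|\leq s$. Starting from $(s,-s,x)$, split the third entry into $\pm Ts$. Then split the first entry of $(s,-s,Ts)$ into $\pm Ts$, and the second entry of $(s,-s,-Ts)$ into $\pm Ts$. On all these segments, $\lambda_{\max}$ and $|\lambda_{\min}|$ lie in $[s,Ts]$, so the segments lie in $\mathcal C$. The endpoints $(-Ts,-s,Ts)$ and $(s,Ts,-Ts)$ are good of size $Ts$, and their total weight is $\frac12(1-\frac1T)>\frac14$.

The matrix $M$ is good of size one. After $k$ rounds, the Hessian has norm $T^k$ on a set of measure at least $4^{-k}|B_1|$. This proves \eqref{lam}.

\step{2} Choose increasing radii $L_k\geq1$ that exceed the Lipschitz constant of $G(M+D^2\fhi_k)$. Take independent Poisson processes of intensities $2^{-k}L_k^{-n}$, and place a ball $B_{L_k}(z)$ of type $k$ at each point $z$ of the $k$-th process. Almost surely, this family of balls is locally finite. Keep a ball if it meets no other ball of the same or a larger type. The balls that are kept are disjoint, and each ball is kept with probability at least $e^{-|B_2|}$. Define
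\begin{align*}
v(y):=\sum_{\text{kept balls}}L_k^2\,\fhi_k\Big(\frac{y-z}{L_k}\Big),\qquad A:=G(M+D^2v).
\end{align*}
These fields are stationary, and the underlying Poisson system is ergodic. The field $A$ has Lipschitz constant at most one, and $A:(M+D^2v)=0$.

For $\eta\in(0,\frac12)$, the expected number of balls $B_L(z)$ with $L>\eta|z|$ is $\eta^{-n}|B_1|$, which is finite. If $y$ lies in any other ball, then $L\leq2\eta|y|$, and so $|v(y)|\leq4\eta^2|y|^2$. Hence $v$ is strictly subquadratic. By Theorem \ref{Thm: Main}, $D^2v=D^2v_M$. Finally, \eqref{lam} gives
\begin{align*}
\E|M+D^2v(0)|^p\geq e^{-|B_2|}\sum_{k\geq1}2^{-k}\int_{B_1}|M+D^2\fhi_k|^p=\infty .
\end{align*}
\end{proof}

\subsection{Nonuniqueness without stationarity}\label{Subsec: nonunique}

Nadirashvili and Vl\u adu\c t \cite{NV13} constructed a uniformly elliptic operator $F(M)$ in dimension five with a nonzero solution $w$ of $F(D^2w)=0$ that is smooth away from the origin and homogeneous of a degree in $(1,2)$. Since $D^2w\to0$ at infinity, $F(0)=0$. Both $0$ and $w$ then satisfy \eqref{cell} with $M=0$, and their difference is not affine.

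\section{Conclusion and Open Questions}\label{Sec: conc}

We have shown that stationarity and ergodicity suffice for the solvability of the cell problem in nondivergence-form, for linear and fully nonlinear equations alike. The correctors are unique and depend continuously on the matrix. They describe the Hessian of $u^\eps$, they classify the solutions of quadratic growth of linear equations, and they give the derivative of the effective operator for smooth convex equations.

These results are qualitative. In particular, they do not decide which random diffusion matrices are type-$\eps^2$, beyond the case of quadratic data in Corollary \ref{Cor}. We end with three questions.

\begin{question}
Does Theorem \ref{Thm: Liouville} extend to convex nonlinear operators under ergodicity alone? The missing ingredient is an almost sure bound on $v_M-v_N$ that is uniform in $M$ and $N$.
\end{question}

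\begin{question}
Does Theorem \ref{Thm: C1} hold without convexity? In that case $A_M$ need not be continuous, and the proof of Lemma \ref{Lmm: cont} does not apply.
\end{question}

\begin{question}
Among stationary ergodic diffusion matrices with bounded correctors, which ones homogenize at rate $\calO(\eps^2)$ for all smooth data?
\end{question}

\end{document}
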